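\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tint}{t_{\mathrm{int}}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Intertwinings and monotonicity in the temperature\\ for Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
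We prove that, for the ferromagnetic Ising model on an arbitrary graph, the mutual information between a spin and a set of spins is a non-decreasing function of every coupling constant. This answers a question of Evans, Kenyon, Peres and Schulman, and shows that the free Gibbs state of any locally finite graph has a single extremality threshold. The proof rests on a second order intertwining inequality between heat-bath updates and a non-local discrete gradient. As a further application, the integrated autocorrelation times of the spins under the Glauber dynamics are monotone in the couplings, and the relaxation and mixing times are monotone up to a factor polynomial in the size of the graph. The exact monotonicity of the relaxation time, conjectured by Peres, is not proved here.

\paragraph{Mathematics Subject Classification (MSC2020):} 60E15; 82B20, 60J27, 82C20, 94A17.
\end{abstract}

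\tableofcontents

\section{Introduction}

Let $V$ be a set of $n$ vertices and $J=(J_{xy})$ a family of non-negative coupling constants indexed by the pairs of vertices. The ferromagnetic Ising model is the probability measure on $\Omega=\{-1,1\}^V$ given by
\begin{align*}
\pi_J(\sigma)&\propto\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y\Big),&\sigma\in\Omega.
\end{align*}
The model on a graph at inverse temperature $\beta$ is obtained by taking $J_{xy}=\beta$ on the edges and $0$ elsewhere. We write $J\leq J'$ when $J_{xy}\leq J'_{xy}$ for every pair.

By Griffiths' inequalities, all correlations $\pi_J(\sigma_{x_1}\cdots\sigma_{x_k})$ increase with $J$. Much less is known about quantities which depend on $\pi_J$ in a non-linear way. A basic one is the mutual information $I_J(\sigma_y;\sigma_S)$ between a spin and the configuration on a set $S$. Among the unsolved problems at the end of \cite{EKPS}, Evans, Kenyon, Peres and Schulman ask (we paraphrase) whether, on a general graph, it decreases with the temperature. On trees this follows from the data processing inequality, and for $|S|=1$ from Griffiths' inequalities. To our knowledge it was open in general, including on $\Z^d$. We answer the question positively: for all $y\in V$ and $S\subset V$,
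\begin{equation}
\label{eq:intro_info}
J\leq J'\quad\Longrightarrow\quad I_J(\sigma_y;\sigma_S)\leq I_{J'}(\sigma_y;\sigma_S).
\end{equation}
In fact the whole law of the posterior mean of $\sigma_y$ increases in the convex order.

Our method has a parallel in the work of Cloez and Delplancke \cite{CD} on birth-death processes. Going beyond the first order relation of \cite{CJ}, they intertwine a second order discrete gradient with the semigroup. The operator which appears has long jumps, and its sign is secured by a monotonicity assumption. They then obtain Stein factors by evaluating the relation at an extremal test function. Our argument on $\Omega$ has a similar outline, although no formula of \cite{CD} carries over as such. The derivative of $\pi_J$ in a coupling is a second order gradient, whose two steps flip random clusters. On increasing functions it reduces to a first order gradient $G$, and $G$ is intertwined with the heat-bath updates through an inequality. Evaluating this inequality at the optimal test for $\sigma_y$ gives \eqref{eq:intro_info}.

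Evaluating it at the solution of a Poisson equation gives results on the Glauber dynamics. Peres conjectured that the relaxation time $\trel$ increases with every coupling; see \cite{Nacu}, and the open problems of \cite{BKMP,LP}. This was proved for cycles and paths by Nacu \cite{Nacu}, and for the complete graph with equal couplings by Kargin \cite{Kargin}. Shirai \cite{Shirai} showed that the mean of a spin at a fixed time, starting from the all-plus state, need not be monotone. We prove on every graph that the integrated autocorrelation time of each spin is monotone, and that
\begin{equation*}
J\leq J'\quad\Longrightarrow\quad \trel(J)\leq 2n^2(4m+1)^2\,\trel(J'),
\end{equation*}
where $m$ is the number of pairs with $J_{xy}>0$. Polynomial mixing is therefore inherited by higher temperatures and by subgraphs. Peres's conjecture is the same inequality with the factor $1$, and it remains open.

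Several ingredients are borrowed. Working with two replicas goes back to Ginibre \cite{Ginibre}. Clusters for pairs of replicas appear in \cite{CMR}, and more recently in \cite{EHL}. The rearrangement in our main proof is the two-point symmetrization of \cite{BT}. The path argument of Section \ref{sect:proof_dyn} is a variant of those of \cite{JS,GJ}, close in form to \cite{FGZ}.

Section \ref{sect:main} contains the intertwining inequality, Theorem \ref{thm:main}, and its application to \eqref{eq:intro_info}. Section \ref{sect:dyn} concerns the Glauber dynamics and Section \ref{sect:examples} gives examples. The longer proofs are postponed to Sections \ref{sect:proof_main} and \ref{sect:proof_dyn}.

\section{Main result}
\label{sect:main}

We write $\pi$ for $\pi_J$ when no confusion can arise. A function on $\Omega$ is \emph{increasing on} $B\subset V$ if it is non-decreasing in each coordinate of $B$, and \emph{increasing} if this holds for $B=V$. The heat-bath update of $B$ and the associated covariance are
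\begin{align*}
E_Bf&=\pi(f\,|\,\sigma_{V\setminus B}),&\Cov_B(f,h)&=E_B(fh)-E_Bf\,E_Bh,&\Var_Bf&=\Cov_B(f,f).
\end{align*}
The role of the first order relation is played by the following classical consequence of the FKG inequality \cite{FKG}, which says in particular that $E_B$ preserves the sign of the discrete gradient.

\begin{proposition}[First order monotonicity]
\label{prop:fkg}
Let $B\subset V$. If $f$ is increasing, so is $E_Bf$. If $f$ and $h$ are increasing on $B$, then $\Cov_B(f,h)\geq0$.
\end{proposition}

Fix two distinct vertices $a,b$ and set $D=\partial/\partial J_{ab}$. Let $\sigma$ and $\tau$ have law $\pi$, and let $\omega_{xy}$ be Bernoulli variables with parameters $1-e^{-4J_{xy}}$. All these variables are independent, and $\E$ denotes their expectation. A pair $\{x,y\}$ is \emph{active} if
$$\omega_{xy}=1,\qquad\sigma_x=\sigma_y,\qquad\tau_x=\tau_y.$$
Let $K_x$ be the cluster of $x$ in the graph of active pairs, and let $\sigma^x$ be the configuration $\sigma$ with all the spins of $K_x$ reversed. The cluster gradient is
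$$\nabla_xf=f(\sigma)-f(\sigma^x).$$
Consider the events $\A_\pm=\{\sigma_a=\sigma_b=\pm1,\ \tau_a\neq\tau_b\}$. If $f$ is increasing, then $\nabla_af$ and $\nabla_bf$ are non-negative on $\A_+$ and non-positive on $\A_-$. We keep the one which is closer to zero:
\begin{align*}
\gamma f&=\1_{\A_+}\min(\nabla_af,\nabla_bf)+\1_{\A_-}\max(\nabla_af,\nabla_bf),&Gf(\sigma)&=\E[\gamma f\,|\,\sigma].
\end{align*}
The operator $G$ is not linear. In the next statement, $f$ and $Y$ are held fixed when $J$ varies.

\begin{theorem}[Second order intertwining inequality]
\label{thm:main}
Let $f$ be increasing and let $B\subset V$.
\begin{enumerate}
\item[(i)] If $f$ does not depend on $\sigma_B$, then $Gf$ is increasing on $B$.
\item[(ii)] If $Y=c+\sum_x\theta_x\sigma_x$ with $c\in\R$ and $\theta_x\geq0$, then
$$D\,\pi(Yf)\geq2\,\pi(Y\,Gf).$$
\item[(iii)] We have
$$D\,\pi(\Var_Bf)\leq4\,\pi\big(\Cov_B(f,Gf)\big).$$
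\end{enumerate}
\end{theorem}

The proof is given in Section \ref{sect:proof_main}.

\begin{remark}[Meaning of the three statements]
The update $E_B$ does not commute with $G$. What replaces commutation is (i): together with Proposition \ref{prop:fkg}, it gives $\pi(h\,GE_Bf)\geq\pi(h\,E_BGE_Bf)$ for all increasing $f$ and $h$. Statements (ii) and (iii) compare an increase of $J_{ab}$ with the substitution $f\to f+2\varepsilon Gf$. To first order, the increase is at least as good for correlations with the spins, and costs no more energy.
\end{remark}

Our first application is the answer to the question of \cite{EKPS}.

\begin{theorem}[Monotonicity of the posterior mean]
\label{thm:convex}
Let $S\subset V$, let $Y=\sum_x\theta_x\sigma_x$ with $\theta_x\geq0$, and set $M_J=\pi_J(Y\,|\,\sigma_S)$. For every convex function $\Phi:\R\to\R$,
$$J\leq J'\quad\Longrightarrow\quad\pi_J\big(\Phi(M_J)\big)\leq\pi_{J'}\big(\Phi(M_{J'})\big).$$
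\end{theorem}

\begin{proof}
Since $M_J$ is centered for every $J$, it is enough to treat $\Phi(t)=(t-c)_+$ with $c\in\R$. We may also let a single coupling $J_{ab}$ vary. Set $u(J)=\pi_J((M_J-c)_+)$, fix $J$, and put
$$F=\1_{\{M_J>c\}},\qquad B=V\setminus S.$$
The function $F$ does not depend on $\sigma_B$, and it is increasing by Proposition \ref{prop:fkg}. Moreover $u(J')\geq\pi_{J'}((Y-c)F)$ for all $J'$, with equality at $J'=J$. By Theorem \ref{thm:main} (ii),
$$\tfrac12D\,\pi\big((Y-c)F\big)\geq\pi\big((Y-c)\,GF\big)=\pi\big(\Cov_B(Y,GF)\big)+\pi\big((M_J-c)\,GF\big).$$
The first term on the right is non-negative, by Theorem \ref{thm:main} (i) and Proposition \ref{prop:fkg}. As $F$ takes the values $0$ and $1$, its cluster gradients are non-negative where $F=1$ and non-positive where $F=0$. The same is true of $GF$, so $(M_J-c)\,GF\geq0$.

The continuous function $u$ thus has a non-negative lower right derivative in $J_{ab}$ at every point. Hence it is non-decreasing.
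\end{proof}

\begin{corollary}[Information and entropy]
\label{cor:info}
Let $y\in V$ and $S\subset V$.
\begin{itemize}
\item The mutual information $I_J(\sigma_y;\sigma_S)$ is non-decreasing in $J$.
\item The minimal probability of error in guessing $\sigma_y$ from $\sigma_S$ is non-increasing in $J$.
\item The entropy of $\sigma_S$ is non-increasing in $J$.
\end{itemize}
\end{corollary}

\begin{proof}
Take $Y=\sigma_y$. The mutual information is the mean of the convex function
$$\tfrac12(1+M_J)\log(1+M_J)+\tfrac12(1-M_J)\log(1-M_J)$$
of $M_J\in[-1,1]$, and the probability of error is $\frac12(1-\pi_J(|M_J|))$. If $S=\{x_1,\dots,x_k\}$, the entropy of $\sigma_S$ equals $k\log2-\sum_jI_J(\sigma_{x_j};\sigma_{\{x_1,\dots,x_{j-1}\}})$.
\end{proof}

\begin{remark}[Comparison of experiments]
By Blackwell's theorem \cite{Blackwell}, the case $Y=\sigma_y$ of Theorem \ref{thm:convex} has the following meaning. If $J\leq J'$, there is a Markov kernel on $\{-1,1\}^S$ which maps the law of $\sigma_S$ given $\sigma_y=s$ under $\pi_{J'}$ to the same conditional law under $\pi_J$, for both values of $s$. The data processing argument available on trees is therefore available on every graph, with a kernel which is no longer explicit.
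\end{remark}

On an infinite locally finite graph, let $\mu_\beta$ be the free Gibbs state, that is, the weak limit of the models at inverse temperature $\beta$ on finite induced subgraphs exhausting the graph. Every cylinder has positive probability under $\mu_\beta$. So Theorem \ref{thm:convex} and Corollary \ref{cor:info} pass to the limit when $S$ and the support of $\theta$ are finite. On trees, $\mu_\beta$ is extremal above a critical temperature and not below it \cite{EKPS}. This now holds in general.

\begin{corollary}[Extremality threshold]
\label{cor:extremal}
For every infinite locally finite graph there exists $\beta_r\in[0,\infty]$ such that $\mu_\beta$ is an extremal Gibbs state for $\beta<\beta_r$, and is not extremal for $\beta>\beta_r$.
\end{corollary}

The proof is given in Section \ref{sect:proof_extremal}.

\section{Application to the Glauber dynamics}
\label{sect:dyn}

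\subsection{Basic facts on heat-bath dynamics}

Choose rates $r_B\geq0$, $B\subset V$, which do not depend on $J$ and such that the blocks of positive rate cover $V$. The heat-bath dynamics has generator and Dirichlet form
\begin{align*}
L&=\sum_Br_B(E_B-\mathrm{Id}),&\Dir(f,h)&=-\pi(h\,Lf)=\sum_Br_B\,\pi\big(\Cov_B(f,h)\big).
\end{align*}
It is irreducible and reversible for $\pi$. By Proposition \ref{prop:fkg}, its semigroup $(P_t)_{t\geq0}$ preserves increasing functions. For a centered function $Y$, the Poisson equation $-Lf=Y$ is solved by $f_Y=\int_0^\infty P_tY\,dt$, and
\begin{equation}
\label{eq:variational}
\int_0^\infty\pi(Y\,P_tY)\,dt=\Dir(f_Y,f_Y)=\max_h\big\{2\pi(Yh)-\Dir(h,h)\big\},
\end{equation}
the maximum being attained at $f_Y$. Twice this number is the asymptotic variance of the time averages of $Y$.

The Glauber dynamics is the case where $r_B=1$ for singletons and $r_B=0$ otherwise. Its relaxation time $\trel$ is the inverse of the spectral gap of $-L$. Its mixing time $\tmix$ is the first time at which the total variation distance to $\pi$ is at most $1/4$ from every initial state.

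\subsection{Integrated autocorrelations}

\begin{theorem}[Monotonicity of integrated autocorrelations]
\label{thm:resolvent}
For every heat-bath dynamics, every $\kappa\geq0$ and every $Y=\sum_x\theta_x\sigma_x$ with $\theta_x\geq0$, the quantity
$$\int_0^\infty e^{-\kappa t}\,\pi_J(Y\,P_tY)\,dt$$
is non-decreasing in $J$.
\end{theorem}

\begin{proof}
Adding $\kappa$ to the rate $r_V$ multiplies $P_tY$ by $e^{-\kappa t}$, so we may assume that $\kappa=0$. Fix $J$ and let $f=f_Y$, which is increasing. By Theorem \ref{thm:main} (ii) and (iii), with $f$ held fixed,
$$D\big(2\pi(Yf)-\Dir(f,f)\big)\geq4\pi(Y\,Gf)-4\Dir(f,Gf)=4\pi\big((Y+Lf)\,Gf\big)=0.$$
The maximum in \eqref{eq:variational} is continuous in $J$, and its lower right derivative in $J_{ab}$ is non-negative by the above. Hence it is non-decreasing.
\end{proof}

\subsection{Stein factors, relaxation and mixing times}

From now on we consider the Glauber dynamics. Let $m$ be the number of pairs with $J_{xy}>0$, and set
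\begin{align*}
\tint(J)&=\max_{y\in V}\int_0^\infty\pi_J(\sigma_y\,P_t\sigma_y)\,dt,&K&=2n^2(4m+1)^2.
\end{align*}
The time $\tint$ is non-decreasing in $J$ by Theorem \ref{thm:resolvent}, and $\tint\leq\trel$ by the spectral theorem. A converse inequality is not automatic, because the slowest mode could be almost orthogonal to all the spins. It follows from a uniform bound on solutions of the Poisson equation. We call $f$ odd if $f(-\sigma)=-f(\sigma)$.

\begin{theorem}[Stein factor for odd increasing functions]
\label{thm:stein}
If $f$ is odd and increasing, and if $-Lf\leq\rho$ on $\Omega$, then
$$\|f\|_\infty\leq K\,\tint\,\rho.$$
\end{theorem}

The proof, given in Section \ref{sect:proof_dyn}, uses Theorem \ref{thm:resolvent} once more.

\begin{theorem}[Monotonicity up to a polynomial factor]
\label{thm:poly}
We have $\tint\leq\trel\leq K\tint$ and $\tmix\leq4nK\tint$. Consequently, if $J\leq J'$ and $K$ is computed from $J$, then
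\begin{align*}
\trel(J)&\leq K\,\trel(J'),&\tmix(J)&\leq6nK\,\tmix(J').
\end{align*}
\end{theorem}

\begin{proof}
Let $\lambda=1/\trel$. Every function is a difference of increasing functions, so some increasing $h$ has a non-zero projection $h_\lambda$ on the eigenspace of $\lambda$. Since $h_\lambda=\lim_{t\to\infty}e^{\lambda t}(P_th-\pi(h))$, this projection is increasing (an argument of Peres, see \cite{Nacu}). Then $f(\sigma)=h_\lambda(\sigma)-h_\lambda(-\sigma)$ is a non-zero, odd and increasing eigenfunction. Theorem \ref{thm:stein} with $\rho=\lambda\|f\|_\infty$ gives $\trel\leq K\tint$.

Let $d(t)$ be the worst-case total variation distance to $\pi$ at time $t$, and let $\boldsymbol{+}$ be the all-plus state. The monotone coupling of the chains started from $\boldsymbol{+}$ and from its opposite gives $d(t)\leq\sum_yP_t\sigma_y(\boldsymbol{+})$. Apply Theorem \ref{thm:stein} to each $f_{\sigma_y}$ with $\rho=1$. Since $d$ is non-increasing,
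$$t\,d(t)\leq\int_0^\infty d(s)\,ds\leq\sum_yf_{\sigma_y}(\boldsymbol{+})\leq nK\tint.$$
Hence $\tmix\leq4nK\tint$. The last two inequalities follow from $\tint(J)\leq\tint(J')\leq\trel(J')$ and from the standard bound $\trel\leq\tmix/\log2$.
\end{proof}

\begin{remark}[What is missing for Peres's conjecture]
Suppose that $\lambda$ is simple, and let $f$ be its increasing eigenfunction with $\pi(f^2)=1$. Lemma \ref{lem:square} below gives $D\pi(f^2)=4\pi(f\,Gf)-2\E[(\gamma f)^2]$. With Theorem \ref{thm:main} (iii), this yields
$$D\lambda\leq2\lambda\,\E\big[(\gamma f)^2\big].$$
The conjecture is that $D\lambda\leq0$. We have not been able to absorb the right-hand side into the terms discarded in the proof of (iii).
\end{remark}

\section{Examples}
\label{sect:examples}

\subsection{A fixed guessing rule}

The optimality of $F$ is essential in the proof of Theorem \ref{thm:convex}. Take $V=S=\{y,a,b\}$, let $J_{ab}$ be the only non-zero coupling, and guess $\sigma_y$ by the majority of the three spins. The correlation between $\sigma_y$ and this guess is $\pi(\sigma_a\neq\sigma_b)$, which decreases with $J_{ab}$. So Corollary \ref{cor:info} cannot be obtained by applying a correlation inequality to each increasing rule separately.

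\subsection{The square lattice}

Let $\beta_c$ be the critical inverse temperature of $\Z^2$. Lubetzky and Sly \cite{LS} proved that, on the $N\times N$ box with free boundary conditions, the relaxation time at $\beta_c$ is at most $N^C$ for an absolute constant $C$. By Theorem \ref{thm:poly}, after increasing $C$, the mixing time is at most $N^C$ for every choice of couplings $0\leq J_{xy}\leq\beta_c$ on the edges of the box. This covers all subdomains and all dilutions, with no regularity assumption.

\subsection{Arbitrary sequences of graphs}

Let $(G_k)$ be any sequence of graphs, with $n_k\to\infty$ vertices. By Theorem \ref{thm:poly}, the set of $\beta$ for which the mixing time on $G_k$ is bounded by a power of $n_k$ is an interval containing $0$. Moreover, whenever $a_k/\log n_k\to\infty$, the growth rate
$$\limsup_{k\to\infty}\frac{1}{a_k}\log\trel(G_k,\beta)$$
is a non-decreasing function of $\beta$. At such scales, the conclusion of Peres's conjecture holds exactly.

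\section{Proofs of Section \ref{sect:main}}
\label{sect:proof_main}

\subsection{The derivative in a coupling as a second order gradient}

On $\A_+$ the clusters $K_a$ and $K_b$ are distinct, since $\tau$ is constant on each cluster and $\tau_a\neq\tau_b$. Let $\sigma^{ab}$ be $\sigma$ with both clusters reversed. For a function $F$ on $\Omega$, we write on $\A_+$
\begin{align*}
F_1&=F(\sigma),&F_a&=F(\sigma^a),&F_b&=F(\sigma^b),&F_0&=F(\sigma^{ab}),
\end{align*}
together with $F_\vee=\max(F_a,F_b)$ and $F_\wedge=\min(F_a,F_b)$.

\begin{lemma}[Second order representation]
\label{lem:square}
For all functions $F,h$ and every increasing function $f$,
\begin{align}
D\,\pi(F)&=2\,\E\big[\1_{\A_+}(F_1-F_a-F_b+F_0)\big],\label{eq:square}\\
\pi(h\,Gf)&=\E\big[\1_{\A_+}\big(h_1(f_1-f_\vee)+h_0(f_0-f_\wedge)\big)\big].\label{eq:G}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathsf{A}$ be the set of active pairs. The probability of a triple $(\sigma,\tau,\mathsf{A})$ is proportional to a product over the pairs $\{x,y\}$, with the following factors.
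\begin{itemize}
\item A pair in $\mathsf{A}$ contributes $(e^{2J_{xy}}-e^{-2J_{xy}})\1_{\{\sigma_x=\sigma_y,\,\tau_x=\tau_y\}}$.
\item A pair outside $\mathsf{A}$ contributes $e^{-2J_{xy}}$ if $\sigma_x\tau_x=\sigma_y\tau_y$, and $1$ otherwise.
\end{itemize}
Reversing both $\sigma$ and $\tau$ on a cluster, with $\mathsf{A}$ unchanged, leaves all these factors unchanged.

The event $\{\sigma_a\sigma_b\neq\tau_a\tau_b\}$ splits into four parts according to the value of $(\sigma_a,\sigma_b)$, two of which are $\A_+$ and $\A_-$. The reversals of $K_a$, of $K_b$ and of both are therefore measure-preserving bijections from $\A_+$ onto the three other parts. Now
$$D\,\pi(F)=\E\big[F(\sigma)(\sigma_a\sigma_b-\tau_a\tau_b)\big],$$
and the factor in parentheses equals $2$ on $\A_+\cup\A_-$, $-2$ on the two other parts, and $0$ elsewhere. This proves \eqref{eq:square}.

On $\A_+$ we have $\gamma f=f_1-f_\vee$. At the point of $\A_-$ obtained by reversing both clusters, the two single reversals lead to $\sigma^b$ and $\sigma^a$, so $\gamma f$ equals $f_0-f_\wedge$ there. This proves \eqref{eq:G}.
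\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of (i)]
Since $(\tau,\omega)$ is independent of $\sigma$, it suffices to show that $\sigma\mapsto\gamma f$ is increasing on $B$ for fixed $(\tau,\omega)$. We may assume that $\tau_a\neq\tau_b$, as $\gamma f$ vanishes otherwise. Let $i\in B$, let $\sigma_i=-1$, and let $\hat\sigma$ be $\sigma$ with the spin at $i$ set to $+1$.

Suppose first that $i\in\{a,b\}$. Either $\sigma_a=\sigma_b=-1$ and $\hat\sigma_a\neq\hat\sigma_b$, or $\sigma_a\neq\sigma_b$ and $\hat\sigma_a=\hat\sigma_b=+1$. In both cases $\gamma f(\sigma)\leq0\leq\gamma f(\hat\sigma)$.

Suppose now that $i\notin\{a,b\}$. If $\sigma_a\neq\sigma_b$, both values are $0$, so let $\sigma_a=\sigma_b$. The cluster $K_a$ is the component of $a$ in the fixed graph $\{\{x,y\}:\omega_{xy}=1,\ \tau_x=\tau_y\}$, restricted to the vertices having the same spin as $a$. When we pass from $\sigma$ to $\hat\sigma$:
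\begin{itemize}
\item if $\sigma_a=+1$, the cluster $K_a$ can only grow, and its reversal sets its spins to $-1$;
\item if $\sigma_a=-1$, the cluster $K_a$ can only shrink, and its reversal sets its spins to $+1$.
\end{itemize}
In both cases $\hat\sigma^a\leq\sigma^a$ on $V\setminus\{i\}$. As $f$ is increasing and does not depend on the spin at $i$, we get $f(\hat\sigma^a)\leq f(\sigma^a)$ and $f(\hat\sigma)=f(\sigma)$. So $\nabla_af$ does not decrease. The same holds for $\nabla_bf$, hence for the minimum and the maximum of the two.
\end{proof}

\begin{proof}[Proof of (ii)]
By \eqref{eq:square} and \eqref{eq:G},
$$D\,\pi(Yf)-2\pi(Y\,Gf)=2\,\E\big[\1_{\A_+}(Y_1f_\vee+Y_0f_\wedge-Y_af_a-Y_bf_b)\big].$$
The integrand is linear in $Y$ and vanishes when $Y$ is constant. Let $Y=\sigma_x$. If $x\notin K_a\cup K_b$, the four values of $Y$ coincide and the integrand is $0$. If $x\in K_a$, then $Y_1=Y_b=1$ and $Y_0=Y_a=-1$, so the integrand equals $|f_a-f_b|-(f_b-f_a)\geq0$. The case $x\in K_b$ is symmetric.
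\end{proof}

\begin{proof}[Proof of (iii)]
Let $\varphi=E_Bf$, computed for the couplings $J$, and let $\psi=f-\varphi$. For other couplings $J'$, with conditional expectation $E'_B$,
$$\pi_{J'}(\psi^2)-\pi_{J'}\big((f-E'_Bf)^2\big)=\pi_{J'}\big((\varphi-E'_Bf)^2\big)=O(|J'-J|^2).$$
Hence $D\,\pi(\Var_Bf)=D\,\pi(\psi^2)$, where $\psi$ is held fixed.

Sorting two pairs of numbers in the same order does not increase their Euclidean distance, so
$$\psi_a^2+\psi_b^2\geq(f_\vee-\varphi_\vee)^2+(f_\wedge-\varphi_\wedge)^2.$$
Using $s^2-t^2\leq2s(s-t)$ twice, we deduce
$$\psi_1^2-\psi_a^2-\psi_b^2+\psi_0^2\leq2\psi_1\big((f_1-f_\vee)-(\varphi_1-\varphi_\vee)\big)+2\psi_0\big((f_0-f_\wedge)-(\varphi_0-\varphi_\wedge)\big).$$
The function $\varphi$ is increasing by Proposition \ref{prop:fkg}. Lemma \ref{lem:square} then gives
$$D\,\pi(\psi^2)\leq4\pi(\psi\,Gf)-4\pi(\psi\,G\varphi)=4\pi\big(\Cov_B(f,Gf)\big)-4\pi\big(\Cov_B(f,G\varphi)\big).$$
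Finally, $\varphi$ does not depend on $\sigma_B$, so $G\varphi$ is increasing on $B$ by (i). Thus $\Cov_B(f,G\varphi)\geq0$ by Proposition \ref{prop:fkg}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:extremal}}
\label{sect:proof_extremal}

A Gibbs state is extremal if and only if the tail $\sigma$-field $\mathcal{T}$ is trivial under it \cite[Theorem 7.7]{Georgii}. By forward and backward martingale convergence, for every local function $f$,
\begin{equation}
\label{eq:tail}
\Var_{\mu_\beta}\big(\mu_\beta(f\,|\,\mathcal{T})\big)=\lim_{\Lambda\uparrow V}\ \lim_{S\uparrow V\setminus\Lambda}\Var_{\mu_\beta}\big(\mu_\beta(f\,|\,\sigma_S)\big),
\end{equation}
where $\Lambda$ and $S$ are finite. For $f=\sigma_y$, call this number $q_y(\beta)$. It is non-decreasing in $\beta$ by Theorem \ref{thm:convex} with $\Phi(t)=t^2$. It is therefore enough to show that $\mathcal{T}$ is trivial if and only if $q_y(\beta)=0$ for all $y$.

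The direct implication is clear. Conversely, suppose that all $q_y(\beta)$ vanish, and let $f$ be local. Choose a finite sum $Y=\sum_y\theta_y\sigma_y$ such that $Y+f$ and $Y-f$ are both increasing. Proposition \ref{prop:fkg} passes to the infinite volume limit, so the conditional expectations of $Y+f$ and $Y-f$ given $\sigma_S$ are increasing, and they have a non-negative covariance. This reads
$$\Var_{\mu_\beta}\big(\mu_\beta(f\,|\,\sigma_S)\big)\leq\Var_{\mu_\beta}\big(\mu_\beta(Y\,|\,\sigma_S)\big).$$
By \eqref{eq:tail}, $\mu_\beta(f\,|\,\mathcal{T})$ is constant. Local functions are dense in $L^2(\mu_\beta)$, so $\mathcal{T}$ is trivial. \qed

\section{Proofs of Section \ref{sect:dyn}}
\label{sect:proof_dyn}

It remains to prove Theorem \ref{thm:stein}. We go from $\pi$ to the all-plus state by pinning one spin at a time. For $A\subset V$, let $\pi^A$ be $\pi$ conditioned on $\sigma_A\equiv+1$, and set
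$$\Dir^A(f)=\sum_{i\notin A}\pi^A\big(\Var_{\{i\}}f\big).$$

\subsection{Covariances under a pinning}

\begin{lemma}[Pinned covariance bound]
\label{lem:pinned}
For $A\subset V$, $x\notin A$ and $f$ increasing,
$$\Cov_{\pi^A}(\sigma_x,f)\leq(4m+1)\sqrt{\tint\,\Dir^A(f)}.$$
\end{lemma}

\begin{proof}
Consider the graph of the pairs with $J_{xy}>0$. Merge $A$ into a single vertex $o$ and delete the loops; if $A$ is empty, add $o$ as an isolated vertex. We obtain a multigraph with at most $m$ edges. Its random-cluster measure is
$$\nu(\xi)\propto2^{k(\xi)}\prod_{e\in\xi}(e^{2J_e}-1),$$
where $\xi$ is a set of edges and $k(\xi)$ is its number of clusters. Give the spin $+1$ to the cluster $W$ of $o$, and independent uniform spins to the other clusters. The resulting configuration has law $\pi^A$ \cite{ES}. In this proof, $\E$ refers to this coupling. Define
\begin{align*}
H(\xi)&=\E[f(\sigma)\,|\,\xi],&\delta_y&=\E\big[\sigma_yf(\sigma)\1_{\{y\notin W\}}\big],
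\end{align*}
so that $\delta_o=0$. Since $\E[\sigma_x\,|\,\xi]=\1_{\{x\in W\}}$, we have
\begin{equation}
\label{eq:decomposition}
\Cov_{\pi^A}(\sigma_x,f)=\delta_x+\Cov_\nu\big(\1_{\{x\in W\}},H\big).
\end{equation}

\emph{Step 1: a bound on $\delta_y$.} Given $W$, the spins on the set $U$ of the remaining vertices follow the Ising model $\pi_U$ with the couplings $J$ restricted to $U$. Let $\Dir_U$ be its Glauber Dirichlet form. Setting to zero all couplings which are not inside $U$ does not increase $\tint$, by Theorem \ref{thm:resolvent}, and it makes the dynamics on $U$ autonomous. So \eqref{eq:variational} and the Cauchy--Schwarz inequality give
$$\pi_U(\sigma_yh)^2\leq\tint(J)\,\Dir_U(h,h),\qquad y\in U,$$
for every function $h$ of $\sigma_U$. We apply this to $f$ with the spins outside $U$ set to $+1$, and average over $W$. By Jensen's inequality,
\begin{equation}
\label{eq:delta}
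\delta_y^2\leq\tint\sum_{i\notin A}\E\big[\Var(f\,|\,W,\sigma_{V\setminus\{i\}})\big]\leq\tint\,\Dir^A(f),
\end{equation}
where the last step holds because further conditioning lowers the mean variance.

\emph{Step 2: even subgraphs.} Put $t_e=\tanh J_e$. For a set of edges $\eta$, let $w(\eta)=\prod_{e\in\eta}t_e$, and let $\partial\eta$ be its set of vertices of odd degree. Let $p(\cdot\,|\,\eta)$ be the law of the set obtained from $\eta$ by adding each other edge $e$ independently with probability $t_e$. With $Z=\sum_{\partial\eta=\emptyset}w(\eta)$, we have for all vertices $u,v$
\begin{equation}
\label{eq:loop}
\sum_{\partial\eta=\{u\}\sd\{v\}}w(\eta)\,p(\xi\,|\,\eta)=Z\,\nu(\xi)\,\1_{\{u\leftrightarrow v\text{ in }\xi\}}.
\end{equation}
This is the coupling of \cite{GrJa}, and it is checked as follows. For $\eta\subset\xi$, the summand equals $\prod_{e\in\xi}t_e\prod_{e\notin\xi}(1-t_e)$. The number of admissible $\eta$ is a constant times $2^{|\xi|+k(\xi)}$ if $u\leftrightarrow v$, and $0$ otherwise. Finally $2t_e/(1-t_e)=e^{2J_e}-1$, and the case $u=v$ fixes the normalization. Summing \eqref{eq:loop} over $\xi$ shows that the total weight of the sets with $\partial\eta=\{u\}\sd\{v\}$ is at most $Z$.

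Let $\bar H(\eta)=\sum_\xi p(\xi\,|\,\eta)H(\xi)$. By \eqref{eq:loop},
$$Z^2\Cov_\nu\big(\1_{\{x\in W\}},H\big)=\sum_{\partial\eta=\{x,o\},\ \partial\eta'=\emptyset}w(\eta)w(\eta')\big(\bar H(\eta)-\bar H(\eta')\big).$$
In each set of edges whose odd vertices are $x$ and $o$, fix a self-avoiding path from $x$ to $o$. Let $\Gamma$ be the path chosen in $\eta\sd\eta'$. The map $(\eta,\eta')\mapsto(\eta'\sd\Gamma,\eta\sd\Gamma)$ is an involution of the index set which preserves $w(\eta)w(\eta')$. We may therefore replace $\bar H(\eta)$ by $\bar H(\eta'\sd\Gamma)$ in the sum.

\emph{Step 3: moving along the path.} Let $e_1,\dots,e_\ell$ be the edges of $\Gamma$ and $x=v_0,\dots,v_\ell=o$ its vertices. Let $\eta_k$ and $\eta'_k$ be the symmetric differences of $\eta$ and $\eta'$ with $\{e_1,\dots,e_k\}$. Then
\begin{align*}
w(\eta_k)w(\eta_k')&=w(\eta)w(\eta'),&\partial\eta_k&=\{v_k\}\sd\{o\},&\partial\eta'_k&=\{x\}\sd\{v_k\},
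\end{align*}
and $\bar H(\eta'\sd\Gamma)-\bar H(\eta')$ is the sum over $0\leq k<\ell$ of $\bar H(\eta'_k\sd\{e_{k+1}\})-\bar H(\eta'_k)$. The triple $(\eta_k,\eta_k',e_{k+1})$ determines $\eta\sd\eta'$, hence $\Gamma$, $k$ and $(\eta,\eta')$.

Set $d_eH(\xi)=H(\xi\cup\{e\})-H(\xi\setminus\{e\})$. The edges are independent under $p(\cdot\,|\,\zeta)$, so for every set of edges $\zeta$,
$$\big|\bar H(\zeta\sd\{e\})-\bar H(\zeta)\big|\leq(1-t_e)\sum_\xi p(\xi\,|\,\zeta)\,|d_eH(\xi)|.$$
Fix the edge $e=e_{k+1}$ and its endpoint $v=v_k$. The sum over $\eta_k$ contributes at most $Z$. By \eqref{eq:loop}, the sum over $\eta_k'$ contributes at most $Z(1-t_e)\,\nu(|d_eH|)$. Each edge has two endpoints, so
\begin{equation}
\label{eq:path}
\Cov_\nu\big(\1_{\{x\in W\}},H\big)\leq2\sum_e(1-t_e)\,\nu\big(|d_eH|\big).
\end{equation}

\emph{Step 4: back to the spins.} Let $e$ have endpoints $u$ and $v$. If they are connected in $\xi\setminus\{e\}$, then $d_eH=0$. Otherwise, given the other edges, $e$ is absent with probability $2/(e^{2J_e}+1)=1-t_e$. Hence
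$$(1-t_e)\,\nu\big(|d_eH|\big)=\nu\big(|d_eH|\,\1_{\{u\not\leftrightarrow v\text{ in }\xi\}}\big).$$
When $u\not\leftrightarrow v$, adding $e$ amounts to conditioning on $\sigma_u=\sigma_v$, so $d_eH=\E[\sigma_u\sigma_vf\,|\,\xi]$. At least one endpoint, say $u$, is outside $W$. Let $\Delta\geq0$ be the increment of $f$ when the spin of the cluster of $u$ goes from $-1$ to $+1$. Then
$$|d_eH|=\tfrac12\big|\E[\sigma_v\Delta\,|\,\xi]\big|\leq\tfrac12\E[\Delta\,|\,\xi]=\E[\sigma_uf\,|\,\xi].$$
The identity on the right also shows that $\E[\sigma_yf\,|\,\xi]\geq0$ for every $y\notin W$. It follows that $(1-t_e)\,\nu(|d_eH|)\leq\delta_u+\delta_v$. With \eqref{eq:decomposition} and \eqref{eq:path}, we obtain
$$\Cov_{\pi^A}(\sigma_x,f)\leq(4m+1)\max_y\delta_y,$$
and \eqref{eq:delta} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stein}}

Let $M=f(\boldsymbol{+})$. As $f$ is odd and increasing, $M=\|f\|_\infty$ and $\pi(f)=0$. Also $\rho\geq0$, because $\pi(Lf)=0$.

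Let $A\subset V$. We have $0\leq f+M\leq2M$, and $f-E_{\{i\}}f\geq0$ on the support of $\pi^A$ for each $i\in A$. Therefore
$$\Dir^A(f)=\sum_{i\notin A}\pi^A\big((f+M)(f-E_{\{i\}}f)\big)\leq\pi^A\big((f+M)(-Lf)\big)\leq2M\rho.$$
For $x\notin A$ we have $\pi^A(\sigma_x)\geq0$, so Lemma \ref{lem:pinned} gives
$$\pi^{A\cup\{x\}}(f)-\pi^A(f)=\frac{\Cov_{\pi^A}(\sigma_x,f)}{1+\pi^A(\sigma_x)}\leq(4m+1)\sqrt{2\,\tint\,M\rho}.$$
Adding the $n$ vertices one at a time, from $A=\emptyset$ to $A=V$, we find
$$M\leq n(4m+1)\sqrt{2\,\tint\,M\rho}.$$
This is the claimed bound $M\leq K\,\tint\,\rho$. \qed

\begin{thebibliography}{99}

\bibitem{BT} A. Baernstein II and B. A. Taylor. Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space. \emph{Duke Math. J.} 43, 1976.

\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131, 2005.

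\bibitem{Blackwell} D. Blackwell. Equivalent comparisons of experiments. \emph{Ann. Math. Statist.} 24, 1953.

\bibitem{CJ} D. Chafa\"{i} and A. Joulin. Intertwining and commutation relations for birth-death processes. \emph{Bernoulli} 19, 2013.

\bibitem{CMR} L. Chayes, J. Machta and O. Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.

\bibitem{CD} B. Cloez and C. Delplancke. Intertwinings and Stein's magic factors for birth-death processes. arXiv preprint, 2016.

\bibitem{ES} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38, 1988.

\bibitem{EHL} D. van Engelenburg, L. Heeney and M. Lis. Double cluster swapping for spin models: Pfaffian relations and sharpness. arXiv:2609.01362, 2026.

\bibitem{EKPS} W. Evans, C. Kenyon, Y. Peres and L. J. Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.} 10, 2000.

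\bibitem{FGZ} W. Feng, H. Guo and Y. Zhang. An $\widetilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models. arXiv:2609.26197, 2026.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 1971.

\bibitem{Georgii} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, 1988.

\bibitem{Ginibre} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.

\bibitem{GrJa} G. Grimmett and S. Janson. Random even graphs. \emph{Electron. J. Combin.} 16, 2009.

\bibitem{GJ} H. Guo and M. Jerrum. Random cluster dynamics for the Ising model is rapidly mixing. \emph{Ann. Appl. Probab.} 28, 2018.

\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{Kargin} V. Kargin. Relaxation time is monotone in temperature in the mean-field Ising model. arXiv:1103.0327, 2011.

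\bibitem{LP} D. A. Levin, Y. Peres and E. L. Wilmer. \emph{Markov Chains and Mixing Times}. American Mathematical Society, 2009.

\bibitem{LS} E. Lubetzky and A. Sly. Critical Ising on the square lattice mixes in polynomial time. \emph{Comm. Math. Phys.} 313, 2012.

\bibitem{Nacu} \c{S}. Nacu. Glauber dynamics on the cycle is monotone. \emph{Probab. Theory Related Fields} 127, 2003.

\bibitem{Shirai} T. Shirai. A remark on monotonicity for the Glauber dynamics on finite graphs. \emph{Proc. Japan Acad. Ser. A Math. Sci.} 86, 2010.

\end{thebibliography}
\end{document}
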